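\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lb}{\bar\Lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[At most 598 common projective torsion points]{Two elliptic curves have at most 598 common projective torsion points}
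\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi_i\colon E_i\to\P^1$, $i=1,2$, be the quotient maps by $\pm1$ of two complex elliptic curves, and assume that their branch loci differ. Bogomolov, Fu and Tschinkel asked for a uniform bound on the number of points of $\P^1$ that are images of torsion points of both curves. Such a bound is known to exist. B\"ohning, von Bothmer and Hubbard obtained the explicit bound $2p^3+8$ for torsion of order prime to $p$, under hypotheses on the reduction at $p$.

We prove the bound $598$ for all pairs and for torsion of every order. We also show that the Arakelov--Zhang pairing of the two associated Latt\`es maps is at least $1/50$. The proof applies the product formula to the orthogonal matrix that compares the two Klein four-groups acting on $\P^1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and basic setup}\label{sIntro}

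Take two complex elliptic curves $E_1,E_2$, each with a \emph{standard projection} $\pi_i\colon E_i\to\P^1$, that is, a quotient map by $\pm1$. Let $B_i=\pi_i(E_i[2])$ be the branch locus, let $E_i[\infty]$ be the torsion subgroup, and put
\[
S=\pi_1(E_1[\infty])\cap\pi_2(E_2[\infty]).
\]
If $B_1\ne B_2$, then $S$ is finite by Raynaud's theorem \cite{Ray83}. Bogomolov, Fu and Tschinkel \cite{BFT18} conjectured that $|S|$ is then bounded by an absolute constant. How large must that constant be?

Its existence was proved by DeMarco, Krieger and Ye \cite{DKY20} when $|B_1\cap B_2|=3$. The general case follows from uniform Mordell--Lang \cite{DGH21,Kue21,GGK21}, and Poineau \cite{Poi22} gave a dynamical proof. These works give no numerical value. The explicit Manin--Mumford bound $3.2\cdot10^{11}g^{17/3}$ of Yu, Yuan and Zhou \cite{YYZ26} applies when $|B_1\cap B_2|=3$, through a curve of genus $2$, and gives a constant above $10^{12}$. The largest example we know of has $|S|=34$ and is due to Fu and Stoll \cite{FS22}.

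B\"ohning, von Bothmer and Hubbard \cite{BBH24} set out to find bounds of realistic size. They show that at most $2p^3+8$ points of $S$ come from torsion of order prime to $p$. Their hypothesis is that the curves and projections have good reduction at an unramified place above $p$, with branch loci that remain disjoint there. They also give refinements, a conditional version for multiplicative reduction, and a bound for all torsion that depends on two primes and on the Galois action. The admissible primes depend on the pair and can be arbitrarily large.

We remove the prime and all the hypotheses. Translation by $E_i[2]$ induces a Klein four-group $G_i\subset\mathrm{PGL}_2$. Following \cite{FS22}, we sort pairs by their \emph{type} $(|B_1\cap B_2|,|G_1\cap G_2|)$. Seven types occur.

\begin{theorem}\label{tMain}
If $B_1\neq B_2$, then $|S|\le 598$. More precisely:
\[
\begin{array}{c|cccccc}
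\text{type}&(0,1),\ (1,1)&(2,1)&(3,1)&(0,2)&(2,2)&(0,4)\\ \hline
|S|\le&510&285&151&568&300&598
\end{array}
\]
\end{theorem}

This is below $2p^3+8$ for every $p\ge7$. For smaller $p$, and in their refined cases, the bounds of \cite{BBH24} for the prime-to-$p$ part can be smaller. We do not determine the optimal constant, which is now known to lie between $34$ and $598$.

Fu and Stoll \cite[\S3]{FS22} bound the hyperelliptic torsion packet of a bielliptic genus $2$ curve by $4|S|-6$, for an associated pair of type $(3,1)$. This gives an explicit form of the main theorem of \cite{DKY20}.

\begin{corollary}
A complex bielliptic curve of genus $2$, embedded in its Jacobian by a Weierstrass point, contains at most $598$ torsion points.
\end{corollary}

For a pair over $\overline\Q$, let $\En$ be the global energy of the difference of the two canonical measures (Section \ref{sEnergy}). In the normalisation of \cite{DKY20}, the Arakelov--Zhang pairing is $\En/2$. Poineau \cite{Poi22} proved that it has a positive lower bound, and we give a value.

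\begin{theorem}\label{tEnergy}
For every pair over $\overline\Q$ with $B_1\ne B_2$, we have $\En\ge1/25$.
\end{theorem}

The overall plan is that of \cite{DKY20,Poi22}: bound $\En$ from above in terms of $|S|$, and from below by the product formula. For the upper bound we regularise point masses, as in \cite{FRL06,Fil17} and in Elkies' estimate for sums of Green functions \cite[VI.5]{Lan88}. The new ingredient is the lower bound. The involutions in $G_1$ and $G_2$ give two orthonormal bases of $\mathfrak{sl}_2$. When the local energies are small, the entries of the transition matrix are small at the archimedean places and cannot be correspondingly large at the finite ones. This use of an auxiliary product is in the spirit of Zagier \cite{Zag93}. The archimedean estimate borrows Hersch's conformal test functions \cite{Her70} and the potential that defines the Douady--Earle barycentre \cite{DE86}. Energies of two segments in the Berkovich line were computed in \cite{DKY20,Poi22}, and related $2$-adic congruences were used by Stoll \cite{Sto17}.

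\medskip

The paper is arranged as follows. Section \ref{sEnergy} fixes notation, and Section \ref{sUpper} proves the upper bound, Proposition \ref{pUpper}. Section \ref{sMatrix} attaches an algebraic number $\Theta$ to the pair. We estimate $\Theta$ at the archimedean places in Section \ref{sArch}, and at the finite places in Sections \ref{sFinite} and \ref{sTwo}. Section \ref{sProof} combines the estimates.

\begin{remark}\label{rReduction}
We make two reductions.

First, suppose that $G_1\cap G_2$ contains an involution, so that the type is $(2a,2b)$. By \cite[\S2]{FS22}, the quotient map $\beta\colon\P^1\to\P^1$ of this involution is covered by $2$-isogenies onto a pair of type $(a+2,b)$, and $|S|=2|S'|-2$ for the corresponding set $S'$. The canonical measures are $\frac12\beta^*$ of those of the new pair, and $\beta^*$ doubles energies, so $\En=\En'/2$. It therefore suffices to treat the types $(\le1,1)$, $(2,1)$, $(3,1)$, and to prove for them
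\begin{equation}\label{eGoal}
|S|\le510,\ 285,\ 151\qquad\text{and}\qquad \En\ge0.04,\ 0.08,\ 0.16,
\end{equation}
respectively.

Second, the pair and any finite subset of $S$ are defined over a finitely generated $\overline\Q$-algebra. A general specialisation to $\overline\Q$ preserves the type, keeps the points distinct, and takes torsion points to torsion points.
\end{remark}

From now on we therefore work under the following assumption.

\begin{assumption}\label{aBasic}
We have $G_1\cap G_2=\{1\}$. The pair is defined over a number field $K$, which we enlarge to contain the finitely many algebraic numbers that occur below.
\end{assumption}

\section{Green functions and energy}\label{sEnergy}

For a place $v$ of $K$, put $n_v=[K_v:\Q_v]/[K:\Q]$, and let $|\cdot|$ extend the usual absolute value of $\Q_v$. For finite $v$, put $\eps=-\log|2|$. Thus $\sum_{v\mid\infty}n_v=1$ and $\sum_{v\nmid\infty}n_v\eps=\log2$. We omit the index $v$ from most local quantities, and we write $a^+=\max(a,0)$.

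We use potential theory on the Riemann sphere or on the Berkovich line over $\C_v$ \cite{BR10,FRL06}, normalised by $dd^c\log|x-a|=\delta_a-\delta_\infty$. In the Berkovich line, $\zeta(a,R)$ is the point given by the disc of centre $a$ and radius $R$, and $\dist$ is the path metric. The Dirichlet integral $D(F)$ is $\frac1{2\pi}\int|\nabla F|^2$ on the sphere and $\int (F')^2$ on the tree. If $\nu=-dd^cU$ with $U$ continuous, its energy is $\|\nu\|^2=\int U\,d\nu=D(U)$. Both $D$ and $\|\cdot\|$ are M\"obius invariant, and for all real $\theta$,
\begin{equation}\label{eCS}
\Big(\int F\,d\nu\Big)^2\le\|\nu\|^2D(F),\qquad \|\nu\|^2\ge2\theta\int F\,d\nu-\theta^2D(F).
\end{equation}

Let $E$ be one of the two curves, and write $x(P)$ for the projection of $P$. Let $\lambda$ be the N\'eron function, normalised as in \cite[Ch.~VI]{Sil94}. It has mean zero for the canonical translation-invariant measure on $E$, and $\sum_vn_v\lambda_v(P)=0$ for nonzero torsion points $P$. The image $\mu$ of the canonical measure on $\P^1$ is invariant under the Klein four-group. Put
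\[
g(x(P),x(Q))=\lambda(P+Q)+\lambda(P-Q).
\]
By the quasi-parallelogram law, $g(x,y)=-\log|x-y|+\phi(x)+\phi(y)$, where $\phi$ is a potential of $\mu$. Also $\int g(x,y)\,d\mu(y)=0$. We attach a number $\Lambda\geq 0$ to $E$ and $v$ as follows.

\emph{Archimedean places.} Write $E=\C/(\Z+\omega\Z)$ with $\omega$ in the standard fundamental domain, and put $\Lambda=\pi\im\omega>2.72$. With $q=e^{2\pi i\omega}$ and $u=e^{2\pi iz}$, we have $|q|=e^{-2\Lambda}$ and
\begin{equation}\label{eNeron}
\lambda(z)=\frac\Lambda6-\log|2\sin\pi z|+\frac{\pi^2(\im z)^2}{\Lambda}-\sum_{n\ge1}\log\big|(1-q^nu)(1-q^n/u)\big|.
\end{equation}

\emph{Good reduction over $\C_v$.} Put $\Lambda=0$. Here $\lambda\ge0$, the measure $\mu$ is the point mass at a point $o$, and $g(x,y)=\dist(o,[x,y])$.

\emph{Multiplicative reduction.} Write $E=\C_v^\times/q^\Z$ with $|q|=e^{-2\Lambda}$. The canonical measure is uniform on the skeleton $\mathbb R/\Z$. Let $\beta$ be the retraction to the skeleton, and let $\mathbf B$ be the periodic function equal to $t^2-t+\frac16$ on $[0,1]$. Then $\lambda(P)\ge\Lambda\mathbf B(\beta(P))$. If $y$ is the image of a point $\beta'$ of the skeleton, then
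\begin{equation}\label{eSkeleton}
g(x(P),y)=\Lambda\mathbf B(\beta(P)+\beta')+\Lambda\mathbf B(\beta(P)-\beta').
\end{equation}

\begin{lemma}\label{lMin}
We have $\lambda\ge-\Lambda/12$ at finite places, and $\lambda\ge-\Lambda/12-2e^{-\Lambda}$ at archimedean places.
\end{lemma}

\begin{proof}
The first claim follows from $\mathbf B\ge-1/12$. For the second, \eqref{eNeron} says that $e^{-\lambda}=|\vartheta_1(z)/\eta|\,e^{-\Lambda\beta^2}$ with $\beta=\im z/\im\omega$. Put $t=e^{-\Lambda}<0.066$. A periodised Gaussian is largest at the integers, so by the triple product formula
\[
|\vartheta_1(z)|e^{-\Lambda\beta^2}\le\sum_{n\in\Z}t^{(n+\frac12+\beta)^2}\le\sum_{n\in\Z}t^{n^2}=\prod_{n\ge1}(1-t^{2n})(1+t^{2n-1})^2.
\]
It remains to use $|\eta|\ge e^{-\Lambda/12}\prod(1-t^{2n})$ and $\sum\log(1+t^{2n-1})\le t$.
\end{proof}

For the two curves we write $\lambda_i,\mu_i,g_i,\Lambda_i$, and we put
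\[
\Lb=\tfrac12(\Lambda_1+\Lambda_2),\qquad \En_v=\|\mu_1-\mu_2\|^2,\qquad \En=\sum_vn_v\En_v.
\]
We have $g_1(x,y)-g_2(x,y)=\psi(x)+\psi(y)$ for a continuous function $\psi$. Integrating this identity gives
\begin{equation}\label{ePsi}
\int\psi\,d\mu_2=-\int\psi\,d\mu_1=\frac{\En_v}2,\qquad \psi(x)=\int g_1(x,y)\,d\mu_2(y)-\frac{\En_v}2.
\end{equation}
It follows that the Green function of mean zero for $\bar\mu=\frac12(\mu_1+\mu_2)$ is
\[
\bar g=\tfrac12(g_1+g_2)-\tfrac14\En_v .
\]

\section{Bounds on common torsion points in terms of the energy}\label{sUpper}

Let $(\mu,g)$ be one of $(\mu_i,g_i)$ or $(\bar\mu,\bar g)$. For a classical point $x$ and a real number $t$, put
\[
F=\min(g(x,\cdot),t),\qquad T(x,t)=\int(g(x,y)-t)^+d\mu(y).
\]
The function $\phi-F$ is a maximum of two subharmonic functions, so $\nu=\mu-dd^cF$ is a probability measure. Since $\int F\,d\mu=-T(x,t)$, we have
\begin{equation}\label{eTrunc}
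\int g(\cdot,y)\,d\nu(y)=F+T(x,t),\qquad D(F)=\int F\,d(\nu-\mu)\le t+T(x,t).
\end{equation}

\begin{lemma}\label{lTail}
Consider a single curve $E$, and let $x=x(P)$. In the second choice of $t$ in each part, assume $2P\ne0$.
\begin{enumerate}
\item If $v$ is finite, then $T(x,t)=0$ for $t=\Lambda/3$ and for $t=\Lambda/6+\lambda(2P)$.
\item If $v$ is archimedean and $0<s\le0.3$, then $T(x,t)\le s^2/(4\Lambda)$ for
\[
t=\tfrac\Lambda3-2\log s+0.12\quad\text{and for}\quad t=\tfrac\Lambda6+\lambda(2P)-\log s+0.95 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For good reduction, $g(x,o)=0$. Otherwise, \eqref{eSkeleton} is convex in $\beta'$ away from $\pm\beta(P)$. Its maximum is therefore $\Lambda/6+\Lambda\mathbf B(2\beta(P))$.

(2) Put $r=s/2\pi$, and let $\|z\|$ be the distance from $z$ to the lattice. For $0<2\pi|z|\le0.6$, the function $\log|\sin(\pi z)/\pi z|$ and the last two terms of \eqref{eNeron} are at most $0.016$, $0.0331$ and $0.0105$ in absolute value. Hence
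\begin{equation}\label{eLocal}
\big|\lambda(z)+\log(2\pi|z|)-\Lambda/6\big|\le0.06\qquad(0<2\pi|z|\le0.6).
\end{equation}
The function $\lambda_r(z)=\lambda(z)-\log^+(r/\|z\|)$ is continuous on $E$ and subharmonic off the circle $\|z\|=r$. So
\begin{equation}\label{eSup}
\lambda_r\le\Lambda/6-\log s+0.06 .
\end{equation}

We claim that for $|z|=r$ and $w\ne0$ in $E$,
\begin{equation}\label{eShift}
\lambda_r(z+w)\le\lambda(w)+0.89 .
\end{equation}
If $\|z+w\|<r$, then $\|w\|\le2r$, and the claim follows from \eqref{eLocal} and \eqref{eSup} because $\log2+0.12<0.89$. Otherwise represent $z+w$ by $\zeta$ with $|\im\zeta|\le\Lambda/2\pi$, and compare \eqref{eNeron} at $\zeta$ and at $\zeta-z$. The minimum principle gives $|\sin\pi\zeta|\ge\sin\pi r$, so
\[
\Big|\frac{\sin\pi(\zeta-z)}{\sin\pi\zeta}\Big|\le\cosh\pi r+\sinh(\pi r)\sqrt{1+\sin^{-2}\pi r}\le2.03 .
\]
The quadratic term contributes at most $\pi r\le0.15$. Between the two points we have $|qu^{\pm1}|\le e^{0.3-\Lambda}<0.089$, so the series has gradient at most $2\pi\cdot0.103$ and contributes at most $0.031$. The total is less than $0.89$, which proves the claim.

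The function $\lambda_r(z)+\lambda_r(z+w)$ is subharmonic off two circles, which are exchanged by its symmetry $z\mapsto-w-z$. By \eqref{eSup} and \eqref{eShift}, it is at most $\Lambda/6+\lambda(w)-\log s+0.95$ everywhere. By \eqref{eSup}, it is also at most $\Lambda/3-2\log s+0.12$. Finally, $g(x(P),x(P+z))=\lambda(z)+\lambda(z+2P)$, and $\log^+(r/\|z\|)$ has mean $s^2/(8\Lambda)$ on $E$.
\end{proof}

\begin{lemma}\label{lCompare}
For $i=1,2$ we have $\bar g\le g_i+\eta_i$, where $\eta_i=\frac{17}4\En_v+\frac1{48}\Lambda_i$ at finite places, and $\eta_i=\frac{17}4\En_v+\frac1{48}\Lambda_i+0.17$ at archimedean places.
\end{lemma}

\begin{proof}
Take $i=1$. Choose the first value of $t$ in Lemma \ref{lTail}, with $s=0.3$, and let $F$ and $T=T(x,t)$ be formed with $g_1$. By \eqref{ePsi}, \eqref{eCS} and \eqref{eTrunc},
\[
-\psi(x)\le\tfrac12\En_v-\int F\,d\mu_2\le\tfrac12\En_v+T+\sqrt{\En_v(t+T)}\le\tfrac92\En_v+T+\tfrac1{16}(t+T).
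\]
At archimedean places, $t\le\Lambda_1/3+2.53$ and $T\le0.0083$. Classical points are dense, so $-\psi\le\eta_1+\En_v/4$ everywhere. Now use $\bar g(x,y)=g_1(x,y)-\frac12(\psi(x)+\psi(y))-\frac14\En_v$.
\end{proof}

\begin{proposition}\label{pUpper}
Put $\gamma(\Lambda)=\frac{\Lambda}{12}+2e^{-\Lambda}+\frac5{48}(\Lambda-10)^+$. If $S\setminus(B_1\cup B_2)$ contains $N\ge112$ points, then
\[
\frac{N-18}4\,\En\le\frac12\log N+1.52+\sum_{v\mid\infty}n_v\big(\gamma(\Lambda_1)+\gamma(\Lambda_2)\big)+\frac38\sum_{v\nmid\infty}n_v\Lb .
\]
\end{proposition}

\begin{proof}
Fix $v$. For each of the $N$ points $x$, choose a real number $t_x$, and form $F_x$, $T_x$ and $\nu_x$ with $\bar g$. Two applications of \eqref{eTrunc} give
\[
\iint\bar g\,d\nu_x\,d\nu_y\le\bar g(x,y)+T_x+T_y\quad(x\ne y),\qquad \iint\bar g\,d\nu_x\,d\nu_x\le t_x+T_x .
\]
Since $\|\sum_x(\nu_x-\bar\mu)\|^2\ge0$, we obtain
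\[
-\sum_{x\ne y}\bar g(x,y)\le\sum_x(t_x+2NT_x).
\]
Distinct points $x,y\in S$ satisfy $\sum_vn_vg_i(x,y)=0$, and hence $\sum_vn_v\bar g(x,y)=-\En/4$. So $(N-1)\En/4$ is at most the average over $x$ of $\sum_vn_v(t_x+2NT_x)$.

Write $x=\pi_i(P_i)$. Let $t_{x,i}$ be the second value of $t$ in Lemma \ref{lTail} for $E_i$, and take $t_x=\max_i(t_{x,i}+\eta_i)$.

At a finite place, Lemmas \ref{lTail} and \ref{lCompare} give $T_x=0$. Lemma \ref{lMin} lets us replace the maximum by a sum:
\[
t_x\le\tfrac{17}4\En_v+\sum_{i}\big(\lambda_i(2P_i)+\tfrac3{16}\Lambda_i\big).
\]

At an archimedean place, use
\[
s_i^2=\tfrac{10}N\exp\big(-\tfrac5{24}(10-\Lambda_i)^+\big)\le0.09 .
\]
Then $Ns_i^2\le\Lambda_i$; on $[2.72,10]$ it suffices, by convexity, to check this at the endpoints. Therefore $2NT_x\le\sum_iNs_i^2/(4\Lambda_i)\le\frac12$. Moreover,
\[
t_{x,i}+\eta_i=\tfrac{17}4\En_v+\tfrac12\log\tfrac N{10}+\tfrac{50}{48}+1.12+\Big(\lambda_i(2P_i)+\tfrac{\Lambda_i}{12}+\tfrac5{48}(\Lambda_i-10)^+\Big).
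\]
Using Lemma \ref{lMin} again, we get
\[
t_x+2NT_x\le\tfrac{17}4\En_v+\tfrac12\log N+1.52+\sum_i\big(\lambda_i(2P_i)+\gamma(\Lambda_i)\big).
\]
The terms $\lambda_i(2P_i)$ cancel in the sum over $v$, because $2P_i$ is a nonzero torsion point.
\end{proof}

\section{The matrix attached to the two Klein four-groups}\label{sMatrix}

Lift the involutions of $G_1$ to traceless matrices $\sigma_1,\sigma_2,\sigma_3$ with square $1$. They anticommute, so they form an orthonormal basis of $\mathfrak{sl}_2$ for the form $\frac12\tr(XY)$. Define $\tau_1,\tau_2,\tau_3$ from $G_2$ in the same way. The matrix
\[
m_{jk}=\tfrac12\tr(\sigma_j\tau_k)
\]
is then orthogonal. It is independent of the coordinate on $\P^1$, up to the signs and order of its rows and columns. Let $P$ be the product of its nine entries.

A row or column with two zeros would give a common involution. Two zeros in different rows and columns force a row or column with two zeros, by orthogonality. So Assumption \ref{aBasic} implies that \emph{at most one entry vanishes}.

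If an entry vanishes, let $Q_0$ be the product of the other four entries in its row and column. Each entry equals its cofactor up to sign. Hence
\begin{equation}\label{eZero}
\text{both diagonal products of the complementary $2\times2$ block equal $\pm Q_0$.}
\end{equation}
For example, if $m_{11}=0$, then $m_{22}=\pm m_{13}m_{31}$ and $m_{33}=\pm m_{12}m_{21}$.

We distinguish Cases A, B and C, according as there are at most one, exactly two, or three common branch points. When an entry vanishes, we speak instead of Cases A$_0$, B$_0$ and C$_0$.

\emph{Two common branch points.} Take $B_i=\{0,\infty,a_i,a_i'\}$, and put $b_i=a_ia_i'$ and $\Delta_i=(a_i-a_i')^2/b_i$. The involutions of $G_i$ are
\[
b_i/x,\qquad (a_ix-b_i)/(x-a_i),\qquad (a_i'x-b_i)/(x-a_i').
\]
Number them in this order; note that $b_1\ne b_2$. Computing traces, we find for $Q=m_{12}m_{13}m_{21}m_{31}$ that
\begin{equation}\label{eQ}
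m_{11}^2-1=\frac{(b_1-b_2)^2}{4b_1b_2},\qquad Q^2=\frac{(m_{11}^2-1)^4}{\Delta_1\Delta_2}\ne0 .
\end{equation}
So in Case B$_0$ there are two possibilities:
\begin{equation}\label{eB0}
m_{11}=0\text{ and }Q_0=Q,\qquad\text{or}\qquad m_{11}\ne0\text{ and }Q_0^2=\pm m_{11}Q .
\end{equation}
Indeed, if for instance $m_{33}=0$, then $Q_0=\pm m_{11}m_{22}=\pm m_{12}m_{21}$ and $m_{22}=\pm m_{13}m_{31}$.

\emph{Three common branch points.} Take $a_i=1$ and $a_i'=b_i$ above. For $j\ne k$ one finds $m_{jk}^2=(b_1-b_2)^2/(4c_j(b_1)c_k(b_2))$, where $(c_1,c_2,c_3)=(b,1-b,b^2-b)$. Put
\begin{equation}\label{eW}
W=\frac{(b_1-b_2)^3}{8b_1b_2(1-b_1)(1-b_2)}=\pm m_{12}m_{23}m_{31}=\pm m_{21}m_{32}m_{13}.
\end{equation}
Up to sign, $W$ does not depend on the ordering of the three common points. We have $P=\pm m_{11}m_{22}m_{33}W^2$. In Case C$_0$, the zero is on the diagonal, and $Q_0=\pm W$ by \eqref{eZero}.

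\begin{definition}\label{dTheta}
A \emph{line} is a row or a column of $(m_{jk})$. We give the lines the following weights.
\begin{itemize}
\item In Cases A and C, every line has weight $\frac16$.
\item In Case B, the first row and first column have weight $\frac3{10}$, and the other lines have weight $\frac1{10}$.
\item If an entry vanishes, the four lines avoiding it have weight $\frac14$, and the other two are omitted.
\end{itemize}
Let $\Theta$ be the weighted geometric mean of the products of the entries along the lines. Up to a root of unity, it is the nonzero algebraic number in the following table, which also defines constants $w,c,\alpha$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|cccccc}
&\mathrm A&\mathrm A_0&\mathrm B&\mathrm B_0&\mathrm C&\mathrm C_0\\ \hline
\Theta&P^{1/3}&Q_0^{5/4}&(Pm_{11}^2Q)^{1/5}&Q_0^{5/4}&P^{1/3}&Q_0^{5/4}\\
w&8/3&4&16/5&4&8/3&4\\
c&4/3&5/4&4/5&5/8&0&-5/4\\
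\alpha&0.08&0.08&0.08&0.08&0.16&0.16
\end{array}
\]
\end{definition}

For the rest of the paper, put $A=25/8$.

\section{Estimates at the archimedean places}\label{sArch}

Fix an archimedean place. The main estimate concerns one curve $E$ and one arbitrary involution. Put
\[
\kappa(\Lambda)=0.21\quad(\Lambda<5),\qquad \kappa(\Lambda)=-0.1455\,(\Lambda-10)^+\quad(\Lambda\ge5).
\]

\begin{proposition}\label{pInvolution}
Let $\sigma_1,\sigma_2,\sigma_3$ be the involutions attached to $E$, and let $\tau=\sum m_j\sigma_j$ with $\sum m_j^2=1$. Then
\[
\log|m_1m_2m_3|+\tfrac32\log3\le A\,\|\mu-\tau_*\mu\|^2+\kappa(\Lambda).
\]
\end{proposition}

Renumber so that $\sigma_1$ is induced by translation by $1/2$. Choose the coordinate in which $\sigma_1,\sigma_2,\sigma_3$ act as $-x$, $1/x$, $-1/x$. Put $M=\max(\pi,\Lambda)$ and
\[
\varphi(s)=\int\log(e^{-s}|x|^2+e^s)\,d\mu(x).
\]
The function $\varphi$ is even, because $\mu$ is invariant under $1/x$.

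\begin{lemma}\label{lHersch}
\begin{enumerate}
\item If $f$ is real and Lipschitz on the sphere and $f(-x)=-f(x)$, then $\int f^2d\mu\le D(f)/M$.
\item Let $u=2\re(e^{i\vartheta}x)/(e^{-s}|x|^2+e^s)$ and $0\le k<1$. Then
\[
-\frac12\int\log(1-k^2u^2)\,d\mu\le\frac{H(k)}M,\qquad\text{where}\quad H(k)=\sum_{n\ge1}\frac{n+1}{4n^2-1}k^{2n}.
\]
\item For $L\ge0$, we have $\varphi'(L)\le(2L+\frac12)/\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The pull-back of $f$ to $E$ changes sign under translation by $1/2$. Its Fourier series therefore involves only dual lattice vectors with odd first coordinate, and these have length at least $|\omega|/\im\omega$. The integral of its squared gradient over $E$ is $4\pi D(f)$. So $D(f)\ge(\pi|\omega|^2/\im\omega)\int f^2d\mu$, and $\pi|\omega|^2/\im\omega\ge M$.

(2) The function $u$ is a linear coordinate for a conformal identification with the unit sphere. Hence $D(f(u))=\int_{-1}^1f'(u)^2(1-u^2)\,du$. Take the odd function $f$ with $f^2=-\frac12\log(1-k^2u^2)$. The inequality $-\log(1-t)\ge2t/(2-t)$ gives
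\[
f'(u)^2\le\frac{k^2(2-k^2u^2)}{4(1-k^2u^2)^2}=\frac{k^2}4\sum_{n\ge0}(n+2)k^{2n}u^{2n}.
\]
Integrating termwise gives $D(f(u))\le H(k)$. Now apply (1).

(3) Write $x=e^{t+i\vartheta}$. By symmetry, $\varphi'(L)=\int h\,d\mu$, where
\[
h(t)=\tfrac12\big(\tanh(L-t)+\tanh(L+t)\big)=\frac{\sinh2L}{\cosh2t+\cosh2L}.
\]
Applying (1) to $\sqrt h\cos\vartheta$ and $\sqrt h\sin\vartheta$ gives $\Lambda\varphi'(L)\le\int(h+h'^2/4h)\,dt$. We have $\int h\,dt=2L$. Also $|h'|\le2h(1-h)$, so $\int h'^2/4h\,dt\le\frac12\int|h'|(1-h)\,dt\le\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pInvolution}]
Write $\tau=\left(\begin{smallmatrix}a&b\\b'&-a\end{smallmatrix}\right)$ with $a^2+bb'=1$. We may assume that $a\ne0$ and, after conjugating by $\sigma_2$, that $|b|\ge|b'|$. Then
\begin{equation}\label{eProduct}
|m_1m_2m_3|=\tfrac14|a|\,|b^2-b'^2|\le\tfrac14|a|\,(|b|^2+|b'|^2).
\end{equation}
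Let $\Gamma=\log|m_1m_2m_3|+\frac32\log3$.

\emph{Step 1: a test function.} For $L\ge0$, put
\[
F(x)=\log\frac{e^L|ax+b|^2+e^{-L}|b'x-a|^2}{e^L|x|^2+e^{-L}},
\]
so that $F\circ\tau=-F$. Numerator and denominator are Hermitian forms of determinant $1$. The numerator is $Y|x|^2+X+2\re(Zx)$, where
\[
X=|b|^2e^L+|a|^2e^{-L},\qquad Y=|a|^2e^L+|b'|^2e^{-L}.
\]
Define $r\ge0$, $s$, $\rho$ and $k$ by
\[
X=e^s\cosh r,\qquad Y=e^{-s}\cosh r,\qquad \rho=\log\cosh r,\qquad k=\tanh r .
\]
The numerator then equals $\cosh r\,(e^{-s}|x|^2+e^s)(1+ku)$, with $u$ as in Lemma \ref{lHersch}. Averaging over $x\mapsto-x$ gives
\[
\int F\,d\mu\ge\rho+\varphi(s)-\varphi(L)-H(k)/M .
\]

Define $d\ge r$ by $\cosh d=\frac12(Xe^L+Ye^{-L})=\cosh r\cosh(s+L)$. Diagonalising the two forms simultaneously turns $F$ into $\log(\cosh(t-d)/\cosh t)$, with $t=\log|x|$. Therefore
\[
D(F)=\int(\tanh(t-d)-\tanh t)^2dt=4G(d),\qquad G(d)=d\coth d-1 .
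\]
Since $\int F\,d(\mu-\tau_*\mu)=2\int F\,d\mu$, inequality \eqref{eCS} gives, for $\theta\geq0$,
\begin{equation}\label{eTest}
\|\mu-\tau_*\mu\|^2\ge2\theta\big(\rho+\varphi(s)-\varphi(L)-H(k)/M\big)-\theta^2G(d).
\end{equation}
We will use the expansions
\begin{equation}\label{eSeries}
\rho=\sum_{n\ge1}\frac{k^{2n}}{2n},\qquad \log\cosh d-G(d)=\sum_{n\ge1}\frac{\tanh^{2n}d}{2n(2n+1)}\ge\sum_{n\ge1}\frac{k^{2n}}{2n(2n+1)} .
\end{equation}
Define $L_0\ge0$ by $2|a|^2\sinh2L_0=|b|^2-|b'|^2$. From the formulas for $X$ and $Y$, we have $s=L$ when $L=L_0$, and $|s|\le L$ when $L\ge L_0$.

\emph{Step 2: the case $\Lambda<10$.} Take $L=L_0$, so that the terms in $\varphi$ cancel. Put $U=|a|^2\cosh2L$ and $V=\frac12(|b|^2+|b'|^2)$. Then $\cosh r=\frac12(Xe^{-L}+Ye^L)=U+V$. By \eqref{eProduct} and the inequality $\frac12U^{1/2}V\le((U+V)/3)^{3/2}$,
\[
\Gamma\le\tfrac32\rho-\tfrac12\log\cosh2L=2\rho-\tfrac12\log\cosh d .
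\]
Take $\theta=2/5$, so that $2A\theta=5/2$ and $A\theta^2=1/2$. Then \eqref{eTest} and \eqref{eSeries} give
\[
\Gamma-A\|\mu-\tau_*\mu\|^2\le\sum_{n\ge1}\frac{n+1}{2n+1}\Big(\frac5{2M(2n-1)}-\frac1{2n}\Big)k^{2n}.
\]
If $M\ge5$, no term is positive. In general $M\ge\pi$, so only the first two terms can be positive, and they are at most $0.198$ and $0.01$.

\emph{Step 3: the case $\Lambda\ge10$.} Take $\theta=0.28+0.2/\Lambda$, and put
\[
p=A\theta^2=0.245+\frac{0.35}\Lambda+\frac{0.125}{\Lambda^2},\qquad p'=2A\theta=1.75+\frac{1.25}\Lambda .
\]
Then
\[
p'\Big(1-\frac1{2\Lambda}\Big)-p=1.505+\frac{0.025}\Lambda-\frac{0.75}{\Lambda^2}\ge\frac32 .
\]
Take $L=\max(L_0,L_1)$, where $L_1=(\frac32-p)\Lambda/(2p')-\frac14\ge3$. Put $\tilde L=L+\frac14$ and $\tilde s=|s|+\frac14$. We have four estimates:
\begin{align*}
\Gamma&\le0.955+\tfrac32\rho+\tfrac12|s|-\tfrac32L, & H(k)&\le\tfrac12\rho+0.6,\\
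G(d)&\le\rho+|s|+L-0.69, & \varphi(L)-\varphi(s)&\le(\tilde L^2-\tilde s^2)/\Lambda .
\end{align*}
The first holds because \eqref{eProduct} is at most $\frac12XY^{1/2}e^{-3L/2}$. The second holds because the series $H(k)-\rho/2$ has positive coefficients with sum $\frac14+\frac12\log2$. The third follows from \eqref{eSeries} and $L\ge3$. The fourth is Lemma \ref{lHersch}(3).

Substituting into \eqref{eTest}, we can discard the terms in $\rho$ and obtain
\[
\Gamma-A\|\mu-\tau_*\mu\|^2\le0.955+\frac{0.6p'}\Lambda-0.69p+\frac{1-2p}4+\Omega,
\]
where
\[
\Omega=\Big[(\tfrac12+p)\tilde s-\frac{p'}\Lambda\tilde s^2\Big]-\Big[(\tfrac32-p)\tilde L-\frac{p'}\Lambda\tilde L^2\Big].
\]
The four terms before $\Omega$ add up to at most $1.03$. If $L=L_1$, maximising over $\tilde s$ gives $\Omega\le-(1-2p)\Lambda/(2p')$. If $L=L_0>L_1$, then $\tilde s=\tilde L$ and $\Omega=-(1-2p)\tilde L$, which is smaller still. Finally,
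\[
\frac{(1-2p)\Lambda}{2p'}=\frac{0.51\Lambda-0.7-0.25/\Lambda}{3.5+2.5/\Lambda}\ge0.1455\Lambda-0.31,
\]
as one sees by clearing the denominator. So the right-hand side above is at most $1.34-0.1455\Lambda\le\kappa(\Lambda)$.
\end{proof}

\begin{corollary}\label{cArch}
At every archimedean place,
\[
\log|\Theta|\le-\tfrac32\log3+wA\En_v+\tfrac12\big(\kappa(\Lambda_1)+\kappa(\Lambda_2)\big).
\]
\end{corollary}

\begin{proof}
Put $\nu=\mu_1-\mu_2$. As $\mu_2$ is $G_2$-invariant, $\mu_1-\tau_{k*}\mu_1=\nu-\tau_{k*}\nu$. Decompose $\nu$ orthogonally under the characters of $G_2$. Each nontrivial character is $-1$ on two involutions, so
\[
\|\nu-\tau_{k*}\nu\|^2\le4\En_v,\qquad\sum_{k=1}^3\|\nu-\tau_{k*}\nu\|^2\le8\En_v .
\]
The same holds for the $\sigma_j$. Apply Proposition \ref{pInvolution} to $(E_1,\tau_k)$ for the columns and to $(E_2,\sigma_j)$ for the rows. Then average with the weights of Definition \ref{dTheta}.
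\end{proof}

\section{Places of good or multiplicative reduction}\label{sFinite}

Fix a finite place. The \emph{axis} of an involution is the path joining its fixed points. For one curve $E$, let $I$ be the support of $\mu$, let $o$ be its midpoint, and let $\rho_j$ be the distance from $o$ to the axis of $\sigma_j$.

\begin{lemma}\label{lShape}
\begin{enumerate}
\item We have $0\le\rho_j\le\eps$ and $\rho_1+\rho_2+\rho_3=2\eps$.
\item If $\Lambda>0$, then $\mu$ is uniform on a segment $I$ of length $\Lambda$. This segment lies on the axis of one involution, which we call the \emph{main} one. Two branch points project to each end of $I$, and the main involution exchanges them. The path from $I$ to any branch point follows the main axis for a length $\eps$.
\item Suppose that the branch locus is $\{0,\infty,a,a'\}$ and that $\sigma_1$ exchanges $0$ and $\infty$. Put $\Delta=(a-a')^2/(aa')$ and $p=\dist(o,[0,\infty])$. Then $\rho_1=(\eps-p/2)^+$ and $4(\rho_1-p)\le\log|\Delta|$.
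\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the reduction is good. Let $\sigma_j$ be translation by $T_j\in E[2]$, and put $l_j=\lambda(T_j)\ge0$. The distribution relation $\sum_{T\in E[2]}\lambda(P+T)=\lambda(2P)$ gives $l_1+l_2+l_3=\eps$. The fixed points of $\sigma_1$ are $x(P)$ and $x(P+T_2)$, where $2P=T_1$. Evaluating $g$ at them gives $\rho_1=l_2+l_3$, and similarly for the other indices. Two branch points exchanged by $\sigma_j$ have $g=2l_j$. So $p=2l_1$. As $\Delta$ is a product of cross-ratios of the branch points, $\log|\Delta|=4(l_2+l_3)-8l_1=4(\rho_1-p)$.

Suppose now that the reduction is multiplicative, and use Tate's coordinate \cite[Ch.~V]{Sil94}
\[
X(u)=\sum_{n\in\Z}\frac{q^nu}{(1-q^nu)^2}-2\sum_{n\ge1}\frac{q^n}{(1-q^n)^2}.
\]
The skeleton folds onto the segment from $\zeta(0,|q|^{1/2})$ to $\zeta(0,1)$. The finite branch points satisfy $|X(-1)|=|1/4|$ and $|X(\pm q^{1/2})|=|2q^{1/2}|$. The involution induced by $u\mapsto-u$ has fixed points with $|X(i)|=|1/2|$ and $|X(iq^{1/2})|\le|2q|$. This proves (2).

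Next choose the coordinate in which the involutions are $-x$, $1/x$, $-1/x$, the main one being $-x$. By (2), $o$ is the Gauss point, and the branch points are $\pm\beta^{\pm1}$ with $|\beta|=|2|e^{-\Lambda/2}$. The three axes are at distances $0,\eps,\eps$ from $o$. For the triple $(\rho_1,p,\log|\Delta|)$ we find $(0,\,2\eps+\Lambda/2,\,-8\eps-2\Lambda)$ if $\sigma_1$ is main, and $(\eps,\,0,\,4\eps+\Lambda)$ otherwise.
\end{proof}

For the pair, write $I_i$ and $o_i$, keep $\rho_j$ for $E_1$, and write $\rho_k'$ for $E_2$. Put $d=\dist(o_1,o_2)$.

\begin{lemma}\label{lEntries}
We have $\log|m_{jk}^2-1|\le2(\rho_j+\rho_k'+d-\eps)$. Hence $\log|m_{jk}|\le(\rho_j+\rho'_k-\eps)^++d$.
\end{lemma}

\begin{proof}
Put the fixed points of $\sigma_j$ at $0,\infty$, and let $\beta,\beta'$ be those of $\tau_k$. Then $m_{jk}^2-1=4\beta\beta'/(\beta-\beta')^2$. The distance between the two axes is $\log(\max(|\beta|,|\beta'|)/|\beta-\beta'|)$, and it is at most $\rho_j+d+\rho_k'$.
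\end{proof}

\begin{lemma}\label{lTree}
\begin{enumerate}
\item If $I_1\cap I_2$ has at most one point, then $d\le\frac94\En_v-\frac19\Lb$.
\item Suppose that $J=I_1\cap I_2$ has length $|J|>0$. Let $y_i$ be the distance from $o_i$ to the midpoint of $J$, minus $|J|/2$. Put $\bar y=\frac12(y_1+y_2)$. Then $|y_1-y_2|\le d$, and
\[
\bar y\le\tfrac{25}8\En_v-\tfrac7{30}\Lb,\qquad d\le\tfrac{25}9\En_v+\tfrac19\Lb .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The energy $\En_v$ is the integral over the tree of the square of the $(\mu_1-\mu_2)$-mass lying on one side of a point. So a terminal piece of $I_i$ of length $t$, whose interior misses the other segment, contributes $t^3/(3\Lambda_i^2)$. For every $C>0$,
\begin{equation}\label{eCubic}
t\le C\,\frac{t^3}{3\Lambda_i^2}+\frac{2\Lambda_i}{3\sqrt C}.
\end{equation}

(1) Let the shortest path between $I_1$ and $I_2$ have length $d_0$ and meet $I_i$ at distance $y_i$ from $o_i$. Then $d=d_0+y_1+y_2$, and this path contributes $d_0$ to $\En_v$. For each $i$ with $\Lambda_i>0$, apply \eqref{eCubic} with $t=\Lambda_i/2+y_i$ and $C=9/4$.

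(2) The inequality $|y_1-y_2|\le d$ is the triangle inequality. The longer component of $I_i\setminus J$ has length $\Lambda_i/2+y_i$, so \eqref{eCubic} with $C=25/4$ bounds $\bar y$.

To bound $d$, we may assume $d>0$. Prolong $[o_1,o_2]$ beyond each $o_i$ by one half of $I_i$. Parametrise the resulting segment by $[-\Lambda_1/2,\,d+\Lambda_2/2]$, and let $F$ be the retraction onto it. Then $D(F)=d+\Lb$, $\int F\,d\mu_1\le0$ and $\int F\,d\mu_2\ge d$. Apply \eqref{eCS} with $\theta=1/5$.
\end{proof}

\section{Refinements coming from common branch points}\label{sTwo}

The next two lemmas matter only above $2$. At odd places they follow at once from Lemma \ref{lEntries}.

\begin{lemma}\label{lQ}
If there are two common branch points, then $\log|Q|\le4d$.
\end{lemma}

\begin{proof}
Use the coordinate of \eqref{eQ}. Put $p_i=\dist(o_i,[0,\infty])$ and $\chi(p)=(\eps-p/2)^+-p$. By symmetry we may assume $p_1\ge p_2$. The point $o_i$ is fixed by $b_i/x$, so $|x|_{o_i}=|b_i|^{1/2}$. In particular $\frac12\log|b_1/b_2|\le d$.

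If $o_1$ has radius $R$, then $\log|x|_{o_1}=\log R+p_1$, and
\[
\log|x^2-b_i|_{o_1}=\log R+\log|2\sqrt{b_i}|+\dist\big(o_1,[-\sqrt{b_i},\sqrt{b_i}]\big).
\]
The last distance is $\rho_1$ for $i=1$, and at most $\rho_1'+d$ for $i=2$. Write $b_1-b_2=(x^2-b_2)-(x^2-b_1)$ and use Lemma \ref{lShape}(3). This gives
\[
\log\Big|\frac{b_1-b_2}{2\sqrt{b_1b_2}}\Big|\le d+\max\big(\chi(p_1),\ \chi(p_2)-(p_1-p_2)\big)\le d+\frac{\chi(p_1)+\chi(p_2)}2,
\]
where the last step holds because the slopes of $\chi$ lie in $[-\frac32,-1]$. Now use \eqref{eQ} and $4\chi(p_i)\le\log|\Delta_i|$.
\end{proof}

\begin{lemma}\label{lW}
If there are three common branch points and $I_1\cap I_2$ has at most one point, then $\log|W|\le-\eps+3d$.
\end{lemma}

\begin{proof}
Let $v\mid2$. The three common points lie in three different directions from their centre in the tree. One of these directions contains neither of the two remaining branch points, and we put its common point at $\infty$. Then $E_i$ is $y^2=f_i(x)=x(x-1)(x-b_i)$ with $|b_i|\le1$.

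A minimal Weierstrass equation determines a disc $\xi_i$ in the $x$-line, of radius $R_i$ say. Comparing discriminants gives
\begin{equation}\label{eDisc}
|16b_i^2(1-b_i)^2|=R_i^6e^{-2\Lambda_i}.
\end{equation}
Put $h=x(x-1)$. There are two possibilities.
\begin{itemize}
\item If $|b_i(1-b_i)|\ge|16|$, the reduction is good, $\xi_i=o_i$ and $R_i\ge|4|$. As $G_i$ fixes $o_i$, we have $|x|_{o_i}=|b_i|^{1/2}$ and $|x-1|_{o_i}=|1-b_i|^{1/2}$.
\item Otherwise $e^{-\Lambda_i}=|b_i(1-b_i)/16|$ and $R_i=|4|$. The disc $\xi_i$ is the upper end of $I_i$, and it contains $0$ or $1$.
\end{itemize}
In both cases $|x|\le1$ and $|4h|\le R_i^2$ on $\xi_i$.

Let $R\le1$ be the radius of the smallest disc containing $\xi_1$ and $\xi_2$. The minimal equation has integral coefficients. Hence $|2f_i'|\le R_i^2$ and $|4f_i|\le R_i^3$ on $\xi_i$, and the $3$-division polynomial $\Psi_i=2f_if_i''-f_i'^2$ is bounded by $R^4$ on the large disc.

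Put $\delta=b_1-b_2$, so that $f_2=f_1+\delta h$. Since $h'^2=4h+1$,
\[
\delta^2=\delta\,(4f_1+2hf_1''-2f_1'h')+\Psi_1-\Psi_2 .
\]
Evaluate this at a point of $\xi_1$, where $|f_1''|\le|2|$. We get $|\delta|^2\le\max(|\delta|R^2,R^4)$, and so $|\delta|\le R^2$. Now $\log R^2=\dist(\xi_1,\xi_2)+\log R_1R_2$, so \eqref{eW} and \eqref{eDisc} give
\[
\log|W|\le-\eps+3\dist(\xi_1,\xi_2)+\Lambda_1+\Lambda_2 .
\]
If $\Lambda_i>0$, then $I_i$ descends from $\xi_i$, and the other disc is not properly contained in $\xi_i$. As the segments do not overlap, $d=\dist(\xi_1,\xi_2)+\Lb$. The lemma follows.
\end{proof}

\begin{proposition}\label{pFinite}
At every finite place, $\log|\Theta|\le c\,\eps+wA\En_v-\alpha\Lb$.
\end{proposition}

\begin{proof}
Note that $wA$ is $25/3$ in Cases A and C, $10$ in Case B, and $25/2$ when an entry vanishes.

\emph{Suppose first that $I_1\cap I_2$ has at most one point.} By Lemma \ref{lTree}(1), it suffices to prove
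\[
\log|\Theta|\le c\,\eps+3d\quad\text{in Cases A, B, C},\qquad \log|\Theta|\le c\,\eps+5d\quad\text{in the other cases.}
\]
For odd $v$, this follows from Lemma \ref{lEntries}. For $v\mid2$, write $\rho_j=\eps r_j$ and $\rho_k'=\eps r_k'$. These numbers $r_j,r_k'$ lie in $[0,1]$, each triple has sum $2$, and
\[
\log|m_{jk}|\le\eps(r_j+r_k'-1)^++d\le\eps r_jr_k'+d .
\]
We take the cases in turn.
\begin{itemize}
\item[A:] Summing over all entries gives $\log|P|\le4\eps+9d$.
\item[A$_0$:] Say $m_{11}=0$. Lemma \ref{lEntries} gives $\rho_1+\rho_1'\ge\eps-d$. By \eqref{eZero},
\[
\log|Q_0|=\log|m_{22}m_{33}|\le\max(\eps,\,2\eps-\rho_1-\rho_1')+2d\le\eps+3d .
\]
\item[B:] Here $\Theta^5=\pm m_{11}^3Q^2m_{22}m_{23}m_{32}m_{33}$. By Lemma \ref{lQ},
\[
5\log|\Theta|\le\eps\big(3r_1r_1'+(2-r_1)(2-r_1')\big)+15d\le4\eps+15d .
\]
\item[B$_0$:] By \eqref{eB0} and Lemma \ref{lQ}, $\log|Q_0|$ is at most $4d$ or at most $\frac12(\eps+5d)$.
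\item[C:] By Lemma \ref{lW}, $\log|P|\le\eps\sum r_jr_j'+3d-2\eps+6d\le9d$.
\item[C$_0$:] By Lemma \ref{lW}, $\log|Q_0|=\log|W|\le-\eps+3d$.
\end{itemize}

\emph{Suppose now that $J=I_1\cap I_2$ has positive length.} The main involutions single out a main row and a main column, which meet in the main entry. Put $\eps'=\eps$ if there is a common branch point on each side of $J$, and $\eps'=0$ otherwise. By Lemma \ref{lShape}(2), both main axes contain the same prolongation of $J$ by $\eps'$ at each end.

Use the coordinate in which $G_1$ consists of $\pm x^{\pm1}$, with main involution $-x$. The fixed points $\beta,\beta'$ of the main involution of $E_2$ then satisfy $|\beta|<|\beta'|$ and $\max(|\beta|,|\beta'|^{-1})\le e^{y_1-\eps'}$. Up to roots of unity, the entries of the main column are $(\beta+\beta')/(\beta-\beta')$ and $(1\pm\beta\beta')/(\beta-\beta')$. Argue symmetrically for the main row, and use Lemma \ref{lEntries} for the remaining entries. We find that $\log|m_{jk}|$ is
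\begin{itemize}
\item zero for the main entry;
\item at most $y_1-\eps'$ elsewhere in the main column;
\item at most $y_2-\eps'$ elsewhere in the main row;
\item at most $\eps+d$ for the other four entries.
\end{itemize}
In particular,
\begin{equation}\label{eOverlap}
\log|P|\le4(\eps-\eps')+4(\bar y+d).
\end{equation}
If an entry vanishes, then \eqref{eZero} and $y_i\le\bar y+d/2$ give
\begin{equation}\label{eOverlapZero}
\log|Q_0|\le\begin{cases}2\bar y-2\eps'&\text{if the zero is in no main line,}\\ \eps-\eps'+\bar y+\frac32d&\text{otherwise.}\end{cases}
\end{equation}
By Lemma \ref{lTree}(2),
\begin{align*}
\tfrac43(\bar y+d)&\le8\En_v-0.16\Lb, & \tfrac52\bar y&\le8\En_v-0.5\Lb,\\
\tfrac54(\bar y+\tfrac32d)&\le10\En_v-0.08\Lb, & \tfrac15\max(8\bar y+4d,\,6\bar y+8d)&\le10\En_v-0.1\Lb .
\end{align*}
This settles Cases A and A$_0$.

With three common points we have $\eps'=\eps$, and the main entry is on the diagonal. So \eqref{eOverlap} settles Case C, and the first line of \eqref{eOverlapZero} settles Case C$_0$.

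With two common points there are two possibilities.
\begin{itemize}
\item The points lie on the same side of $J$. Then $m_{11}$ is the main entry. In Case B, we get $5\log|\Theta|\le4\eps+8\bar y+4d$. In Case B$_0$, the zero is in no main line because $Q\ne0$, so the first line of \eqref{eOverlapZero} applies.
\item The points lie on opposite sides of $J$. Then $\eps'=\eps$, and neither the first row nor the first column is main. In Case B, we get $5\log|\Theta|\le2\eps+6\bar y+8d$. In Case B$_0$, either line of \eqref{eOverlapZero} suffices.\qedhere
\end{itemize}
\end{proof}

\section{From the local estimates to the bound}\label{sProof}

\begin{proof}[Proof of Theorems \ref{tMain} and \ref{tEnergy}]
It remains to prove \eqref{eGoal}. Put $\Gamma_0=\frac32\log3-c\log2$. The product formula for $\Theta$, together with Corollary \ref{cArch} and Proposition \ref{pFinite}, gives
\begin{equation}\label{eLower}
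\Gamma_0\le wA\En+\frac12\sum_{v\mid\infty}n_v\big(\kappa(\Lambda_1)+\kappa(\Lambda_2)\big)-\alpha\sum_{v\nmid\infty}n_v\Lb .
\end{equation}
In particular, $\En\ge(\Gamma_0-0.21)/(wA)$. With the values of $\Gamma_0$ in the table below, this exceeds $0.04$ in Cases A and A$_0$, exceeds $0.08$ in Cases B and B$_0$, and exceeds $0.16$ in Cases C and C$_0$. This proves Theorem \ref{tEnergy}.

Now suppose that $S\setminus(B_1\cup B_2)$ contains $N$ points, with $N$ as in the table. Put $h=(N-18)/(4wA)$. In every case, $h\alpha\ge3/8$ and $0.1455\,h\ge3/8$.

Multiply \eqref{eLower} by $h$ and apply Proposition \ref{pUpper}. The finite places then contribute at most zero. At the archimedean places, $\gamma$ is convex, and $2\gamma(\Lambda)+h\kappa(\Lambda)$ is decreasing for $\Lambda\ge10$. Evaluating $\gamma$ at $2.72$, $5$ and $10$, we find that this function is at most $0.87+0.21h$ for $\Lambda<5$, and at most $1.67$ for $\Lambda\ge5$. Therefore
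\begin{equation}\label{eFinal}
h\Gamma_0\le\tfrac12\log N+1.52+\max(0.87+0.21h,\ 1.67).
\end{equation}
The table shows that \eqref{eFinal} fails in every case.
\[
\renewcommand{\arraystretch}{1.15}
\begin{array}{c|c|c|c|c|c}
\text{Case}&\Gamma_0>&N&h&\text{left side}>&\text{right side}<\\ \hline
\mathrm A&0.723&503&14.55&10.51&8.56\\
\mathrm A_0&0.781&503&9.70&7.57&7.54\\
\mathrm B&1.093&280&6.55&7.15&6.59\\
\mathrm B_0&1.214&280&5.24&6.36&6.31\\
\mathrm C&1.647&147&3.87&6.37&5.70\\
\mathrm C_0&2.514&147&2.58&6.48&5.69
\end{array}
\]
So $S$ has at most $502$, $279$ or $146$ points outside $B_1\cup B_2$, respectively. Adding at most $8$, $6$ or $5$ branch points gives \eqref{eGoal}. By Remark \ref{rReduction}, the types $(0,2)$, $(2,2)$ and $(0,4)$ have the bounds $2\cdot285-2=568$, $2\cdot151-2=300$ and $2\cdot300-2=598$.
\end{proof}

\end{document}
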